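\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\balp}{\boldsymbol\alpha}
\newcommand{\bbet}{\boldsymbol\beta}
\newcommand{\bgam}{\boldsymbol\gamma}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rational lines on diagonal cubic hypersurfaces]{Rational lines on diagonal cubic hypersurfaces: lower order terms and heights}
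\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an asymptotic expansion for the number of pairs of integer vectors in a box that generate a line on a diagonal cubic hypersurface in $s\ge13$ variables. For $s\ge17$ it gives the exact order of the error term in the asymptotic formula of Parsell and Yeon. We also count the lines themselves by height, proving the Manin--Peyre conjecture for the variety of lines whenever $s\ge13$.
\end{abstract}

\maketitle

\section{Introduction}

Linear spaces on hypersurfaces were used by Brauer \cite{Bra} and Birch \cite{Bir} to construct rational points. The number of variables needed to guarantee a rational line on a cubic hypersurface has since been lowered several times, and Browning, Chan and Rome \cite{BCR} show that $23$ suffice in the non-singular case. Asymptotic formulae for general forms are due to Brandes \cite{Br14,Br21}. These require many more variables, and they count generating vectors for the linear spaces.

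More is known for diagonal equations. Fix non-zero integers $c_1,\dots,c_s$, and consider
\begin{equation}\label{hyp}
c_1z_1^3+\dots+c_sz_s^3=0.
\end{equation}
The span of two vectors $\bx,\by$ lies on \eqref{hyp} precisely when
\begin{equation}\label{sys}
\sum_{i=1}^s c_ix_i^{3-j}y_i^j=0\qquad(0\le j\le3).
\end{equation}
Let $N_s(X)$ be the number of integer solutions of \eqref{sys} in $[-X,X]^{2s}$. Following earlier work in \cite{Pa00}, Parsell \cite{Pa12} proved for $s\ge29$ that
\begin{equation}\label{AF}
N_s(X)=\sigma X^{2s-12}+O(X^{2s-12-\tau}),
\end{equation}
with $\sigma>0$ and some $\tau>0$. The condition was relaxed to $s\ge21$ by Zhao \cite{Zh}, to $s\ge19$ by Yeon \cite{Ye}, and to $s\ge18$ by Parsell and Yeon \cite{PY}. The last two papers apply a shifting argument to the two-dimensional Parsell--Vinogradov system, and they give only a minute value of $\tau$.

Our first aim is to find the true size of the error term in \eqref{AF}, and to describe the terms that come next.

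\begin{theorem}\label{T1}
Whenever $s\ge13$, one has
\[
N_s(X)=\sigma X^{2s-12}+\sum_{1\le j<(s-12)/4}\Phi_j(X)X^{2s-12-j}+O\bigl(X^{2s-12-(s-12)/4+\eps}\bigr).
\]
Here $\sigma>0$, and each $\Phi_j$ is bounded and is a uniform limit of functions with integer periods. When $s\ge17$, the mean value of $\Phi_1(n)$ over the natural numbers is $(s-6)\sigma$.
\end{theorem}

Thus \eqref{AF} holds with $\tau=1$ when $s\ge17$, and with any $\tau<(s-12)/4$ when $13\le s\le16$. No $\tau>1$ is ever admissible, since $N_s(X)$ is constant between consecutive integers. The best exponent is therefore determined for $s\ge17$, which covers the whole range of \cite{PY}, and is determined up to $\eps$ for $s=16$.

The function $N_s(X)$ counts each line many times, and our second aim is to count each line once. The height $H(\ell)$ of a rational line is the Euclidean length of its primitive Pl\"ucker vector. Equivalently, it is the determinant of the lattice of integer vectors on $\ell$. The lines on \eqref{hyp} form a smooth variety $\mathcal F$ with anticanonical bundle $\mathcal O(s-6)$ and geometric Picard group generated by $\mathcal O(1)$; see \cite{AK,DM}. The conjecture of Manin \cite{FMT} and Peyre \cite{Pe} predicts that, outside an exceptional set, there are asymptotically $CB^{s-6}$ rational lines of height at most $B$, where
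\begin{equation}\label{peyre}
C=\frac{\omega_\infty}{s-6}\prod_p\Bigl(1-\frac1p\Bigr)\omega_p
\end{equation}
and $\omega_p$ is the Tamagawa volume of $\mathcal F(\Q_p)$. Let $\cU\subset\mathcal F$ be the open set of lines on which every point has at least five non-zero coordinates. Let $R(B)$ count the rational lines in $\cU$ of height at most $B$.

\begin{theorem}\label{T2}
Whenever $s\ge13$, one has $C>0$ and
\[
R(B)=CB^{s-6}+O(B^{s-6-\delta})
\]
for some $\delta>0$.
\end{theorem}

The remaining lines can be counted too, and they may well disturb this formula. Let $R^*(B)$ count all rational lines on \eqref{hyp} of height at most $B$.

\begin{theorem}\label{T3}
Let $s\ge13$. If $c_i/c_j$ is a rational cube for some $i\ne j$, then $R^*(B)\sim C_1B^{s-5}$ with $C_1>0$. Otherwise $R^*(B)\sim(C+C_2)B^{s-6}$ with $C_2\ge0$. In the latter case, $C_2>0$ if and only if \eqref{hyp} has a rational point with exactly three non-zero coordinates, or one with exactly four for which the product of the non-zero numbers $c_iz_i$ is a square.
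\end{theorem}

Two things that one would like are not proved here. We do not reach the exponent $\tau=1-\eps$ when $13\le s\le15$. Nor do we obtain an asymptotic formula when $s\le12$. That range lies at or beyond the square-root barrier: for the Fermat cubic with $s=12$, the solutions in which the variables cancel in pairs already number $\gg X^{12}$.

In \S\ref{s2} we bound the twelfth moment of the underlying exponential sum, uniformly for boxes with unequal sides. The input is the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. We pass from the curve to its cone by the iteration of Pramanik and Seeger \cite{PS}; see \cite{BD,BGHS} for other uses of this device. In \S\ref{s3} we prove a Weyl-type inequality with a common denominator for all four coefficients. This allows very wide major arcs in \S\ref{s4}, where the Euler--Maclaurin formula is used as in the work of Vaughan and Wooley \cite{VW} and Schindler \cite{Sc} on a single equation. In \S\ref{s5} we count lattices by means of reduced bases, in the tradition of Schmidt \cite{Schm}, with an over-counting argument like that of Browning and Heath-Brown \cite{BHB}.

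Throughout, $s\ge13$, and implied constants may depend on $s$, $\mathbf c$ and $\eps$. A statement containing $\eps$ is asserted for every $\eps>0$. We write $|\cdot|$ for Euclidean length and $\|\theta\|$ for the distance from $\theta$ to $\Z$. For $\bv=(x,y)$ we put $\nu(\bv)=(x^3,x^2y,xy^2,y^3)$. We regard $(\bx,\by)$ as an $s\times2$ matrix $M$ with rows $\bv_i$, so that \eqref{sys} says that $\Psi(M):=\sum_ic_i\nu(\bv_i)$ vanishes.

\section{A mean value estimate}\label{s2}

We use the following form of the theorem of \cite{BDG}; see also \cite{GLYZ}. Divide $[0,1]$ into equal intervals $J$ of length $\rho$. If $g_J$ are Schwartz functions on $\R^3$, and $\widehat{g_J}$ is supported within distance $\rho^3$ of $\{(u,u^2,u^3):u\in J\}$, then
\begin{equation}\label{dec}
\Bigl\|\sum_Jg_J\Bigr\|_{12}\ll\rho^{-\eps}\Bigl(\sum_J\|g_J\|_{12}^2\Bigr)^{1/2}.
\end{equation}
We also need the sum $g(\theta;Y)=\sum_{|y|\le Y}e(\theta y^3)$. Hua's lemma \cite[Lemma 2.5]{Va} bounds its fourth and eighth moments by $Y^{2+\eps}$ and $Y^{5+\eps}$. H\"older's inequality then gives
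\begin{equation}\label{hua}
\int_0^1|g(\theta;Y)|^n\,d\theta\ll
\begin{cases}Y^{n-9/4+\eps}&(n\ge5),\\ Y^{n-3+\eps}&(n\ge8).\end{cases}
\end{equation}

\begin{lemma}\label{mean}
Let $1\le X\le Y$, and let $\mathcal S$ be any set of integer pairs with $1\le|x|\le X$ and $|y|\le Y$. Then
\[
\int_{[0,1)^4}\Bigl|\sum_{\bv\in\mathcal S}e(\balp\cdot\nu(\bv))\Bigr|^{12}d\balp\ll(XY)^{6+\eps}.
\]
\end{lemma}

\begin{proof}
Fix a natural number $n$, and let $\rho^{-1}$ be the least integer exceeding $(3Y^3)^{1/n}$. Split $\mathcal S$ into $O(\rho^{-3}\log2Y)$ parts, on each of which $1\le x^3/A\le1+\rho^3/4$ for some real $A\ne0$. Fix one part. For an interval $I$, let $f_I(\balp)$ be the sum of $e(\balp\cdot\nu(\bv))$ over the points of this part with $y/x\in I$.

Suppose that $I=[t,t+l)$, and put $u=(y/x-t)/l$. Each of $x^3u$, $x^3u^2$, $x^3u^3$ is a cubic form in $x$ and $y$. Hence there is a linear map $\Pi:\R^4\to\R^3$ with
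\[
\Pi\nu(\bv)=(x^3/A)(u,u^2,u^3).
\]
When $y/x\in I$, this point is within $\rho^3/2$ of $(u,u^2,u^3)$. Take a non-zero Schwartz function $\phi$ on $\R^3$ with $\widehat\phi$ supported in the ball of radius $\rho^3/2$ about the origin. Divide $I$ into intervals $I'$ of length $\rho l$, and apply \eqref{dec} to the functions $\bz\mapsto\phi(\bz)f_{I'}(\balp+\Pi^T\bz)$. Raise the result to the twelfth power and integrate over $\balp$. By periodicity and Minkowski's inequality, we obtain
\[
\|f_I\|_{12}^2\ll\rho^{-\eps}\sum_{I'}\|f_{I'}\|_{12}^2 ,
\]
the norms now being taken on $[0,1)^4$.

Apply this $n$ times, starting from $[-Y,2Y)$. The final intervals are shorter than $X^{-2}$, so each contains at most one of the slopes $y/x$. The points of slope $b/a$, where $a\ge1$ and $(a,b)=1$, have the form $d(a,b)$ with $1\le|d|\le D:=\min(X/a,Y/|b|)$. A twelfth moment counts solutions, and so increases with the set of summation. By \eqref{hua}, this slope therefore contributes $O(D^{3/2+\eps})$ to the sum of squared norms. For $T\ge1$ there are $O(XY/T^2)$ pairs $(a,b)$ with $D\ge T$, so the total over all slopes is $O(XY)$.

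On adding the parts, we find that the $L^{12}$ norm of the original sum is
\[
\ll_n\rho^{-3-n\eps}(XY)^{1/2}\log2Y.
\]
Since $\rho^{-1}\ll Y^{3/n}$, the lemma follows on taking $n$ large.
\end{proof}

By a rectangle we mean a product of two subintervals of $[-1,1]$, with or without their endpoints. For a rectangle $\mathcal D$ and $X\ge3$, define
\[
F(\balp)=F(\balp;\mathcal D)=\sum_{\bv\in X\mathcal D\cap\Z^2}e(\balp\cdot\nu(\bv)).
\]
Using \eqref{hua} for the terms with $x=0$, we deduce from Lemma \ref{mean} that, uniformly in $\mathcal D$,
\begin{equation}\label{twelve}
\int_{[0,1)^4}|F(\balp)|^{12}\,d\balp\ll X^{12+\eps}.
\end{equation}

\section{A Weyl-type estimate on minor arcs}\label{s3}

For $\bth\in\R^n$, put
\[
\cH(\bth)=\min\{q+X^3|q\bth-\ba|:q\in\mathbb N,\ \ba\in\Z^n\}.
\]
Call $\ba/q$ an \emph{approximant} to $\bth$ if $q+X^3|q\bth-\ba|\le X$. There is at most one, since two of them would satisfy $|q'\ba-q\ba'|\le2/X<1$. Note also that $\cH(\bth)\le|c|\,\cH(c\bth)$ for non-zero integers $c$.

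We shall use the cubic case of a theorem of Baker \cite[Theorem 5.1]{Ba}. Let $\eta>0$, and let $N$ be large in terms of $\eta$ and $\eps$. If
\[
\Bigl|\sum_{1\le n\le N}e(\theta_3n^3+\theta_2n^2+\theta_1n)\Bigr|\ge A\ge N^{3/4+\eta},
\]
then there is a natural number $r$ with
\begin{equation}\label{baker}
r\le(N/A)^3N^\eps\quad\text{and}\quad\|r\theta_3\|\le A^{-3}N^\eps.
\end{equation}
Applying this in several directions gives unrelated denominators. The main point of the next proof is to combine them without loss.

\begin{lemma}\label{weyl}
Uniformly in $\mathcal D$ and $\balp$, one has
\[
F(\balp)\ll X^{2+\eps}\bigl(\cH(\balp)^{-1/3}+X^{-1/4}\bigr).
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$, let $X$ be large, and suppose that $|F(\balp)|=X^2/K$ with $K\le X^{1/4-\eta}$. It suffices to prove that $\cH(\balp)\ll K^3X^\eps$. Fix a set $\mathcal E$ of $n\ge4$ pairwise non-proportional primitive vectors in $\Z^2$, containing the standard basis $\be_1,\be_2$. Implied constants may depend on $\eta$ and $\mathcal E$. Let $T$ be the symmetric trilinear form with $T(\bv,\bv,\bv)=6\balp\cdot\nu(\bv)$.

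We first show that, for $\bd,\bd'\in\mathcal E$, the pair $\xi_j=T(\bd,\bd',\be_j)$ $(j=1,2)$ has a good simultaneous approximation. Split the sum into $O(X)$ lines parallel to $\bd$ and apply Cauchy's inequality. Then do the same with $\bd'$. This leaves linear sums over rectangles, and gives
\[
|F(\balp)|^4\ll X^4\sum_{|u|,|u'|\le2X}\ \prod_{j=1}^2\min\bigl(X,\|uu'\xi_j\|^{-1}\bigr).
\]
The terms with $uu'=0$ contribute $O(X^7)$. Let $W$ be the number of integers $|m|\le4X^2$ with $\|m\xi_j\|\le1/X$ for $j=1,2$. On taking differences, one sees that any square of side $1/X$ contains $(m\xi_1,m\xi_2)$ modulo $1$ for at most $W$ integers $1\le m\le4X^2$. The divisor bound thus yields $|F(\balp)|^4\ll X^7+X^{6+\eps}W$, whence $W\gg X^{1+3\eta}$.

By Dirichlet's theorem, write $\xi_j=a_j/q_j+\beta_j$ in lowest terms, with $q_j\le16X^2$ and $|q_j\beta_j|\le(16X^2)^{-1}$. Each $m$ counted by $W$ satisfies
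\[
\|ma_j/q_j\|\le 1/X+1/(4q_j).
\]
If $q_j>X/2$, this allows only $O(X)$ values of $m$, which is too few. Hence $q_j\le X/2$. The last inequality then forces $q_j\mid m$, and so $|m\beta_j|\le1/X$. With $q_0=\operatorname{lcm}(q_1,q_2)$, it follows that
\[
W\ll1+\frac{X^2}{q_0(1+X^3|(\beta_1,\beta_2)|)}.
\]
Therefore $\cH(\xi_1,\xi_2)\ll X^{1-3\eta}$.

Consequently, for each $\bd''=(x,y)\in\mathcal E$, the number $T(\bd,\bd',\bd'')$ has an approximant $r(\bd,\bd',\bd'')$, and
\[
r(\bd,\bd',\bd'')=x\,r(\bd,\bd',\be_1)+y\,r(\bd,\bd',\be_2).
\]
Since approximants are unique, $r$ is symmetric in its three arguments. We may therefore expand each argument in turn. This produces a single rational vector $\bb/q$, with $\bb\in\Z^4$ and $(q,\bb)=1$, such that
\[
r(\bd,\bd,\bd)=\bb\cdot\nu(\bd)/q\qquad(\bd\in\mathcal E).
\]
Put $\bbet=6\balp-\bb/q$ and $q_\bd=q/(q,\bb\cdot\nu(\bd))$.

For each $\bd\in\mathcal E$, some line parallel to $\bd$ contributes $\gg X/K$ to $F(\balp)$. The sum along it has length $O(X)$ and leading coefficient $\balp\cdot\nu(\bd)$. By \eqref{baker} and the uniqueness of approximants,
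\begin{equation}\label{each}
q_\bd\bigl(1+X^3|\bbet\cdot\nu(\bd)|\bigr)\ll K^3X^\eps.
\end{equation}

Any four of the vectors $\nu(\bd)$ have a non-zero Vandermonde determinant. Let $\Delta$ be the product of all these determinants. Since $(q,\bb)=1$, for each prime $p$ all but at most three $\bd\in\mathcal E$ satisfy $\operatorname{ord}_pq_\bd\ge\operatorname{ord}_p(q/\Delta)$. Likewise, all but at most three satisfy $|\bbet\cdot\nu(\bd)|\gg|\bbet|$. Multiplying \eqref{each} over $\mathcal E$ therefore gives
\[
\bigl(q(1+X^3|\bbet|)\bigr)^{n-3}\ll(K^3X^\eps)^n.
\]
As $\cH(\balp)\le6q(1+X^3|\bbet|)$, the proof is completed by taking $n$ large.
\end{proof}

\section{The major arcs}\label{s4}

Let $\cB=\cB_1\times\dots\times\cB_s$ be a product of rectangles, and let $N(X;\cB)$ count the integer solutions of \eqref{sys} with $\bv_i\in X\cB_i$. All estimates in this section are uniform in $\cB$. With $F_i(\balp)=F(c_i\balp;\cB_i)$, orthogonality gives
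\[
N(X;\cB)=\int_{[0,1)^4}\prod_{i=1}^sF_i(\balp)\,d\balp.
\]
The bounds of \eqref{twelve} and Lemma \ref{weyl} hold for each $F_i$.

Let $\Omega$ be the set of triples $\lambda=(q,\ba,\bgam)$ with $q\in\mathbb N$, $\ba\in(\Z/q\Z)^4$, $(q,\ba)=1$ and $\bgam\in\R^4$. Integration with respect to $d\lambda$ means summation over $q$ and $\ba$ and integration over $\bgam$. Write
\[
h=h(\lambda)=q(1+|\bgam|),\qquad\balp_\lambda=\ba/q+\bgam X^{-3}.
\]
For $Q\le X$, uniqueness of approximants shows that $\lambda\mapsto\balp_\lambda$ maps $\{h\le Q\}$ bijectively onto $\{\cH\le Q\}$ modulo $1$. Here $\cH(\balp_\lambda)=h$ and $d\balp=X^{-12}d\lambda$. Define $f_i(\lambda)=X^{-2}F_i(\balp_\lambda)$ and $V_i(\lambda)=S(q,c_i\ba)u_i(c_i\bgam)$, where
\[
S(q,\ba)=q^{-2}\sum_{\mathbf r\bmod q}e(\ba\cdot\nu(\mathbf r)/q),\qquad u_i(\bgam)=\int_{\cB_i}e(\bgam\cdot\nu(\bv))\,d\bv.
\]

\begin{lemma}\label{EM}
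There are functions $E_{i,j}(\lambda;X)\ll_jh^j$ such that, for each fixed $J\ge0$ and all $\lambda$ with $h\le X$,
\[
f_i=V_i+\sum_{j=1}^JE_{i,j}X^{-j}+O\bigl((h/X)^{J+1}\bigr).
\]
If $\cB_i=[-1,1]^2$, then $E_{i,j}$ has period $q$ in $X$, and $E_{i,1}$ has mean zero over a period.
\end{lemma}

\begin{proof}
Let $I\subseteq[-1,1]$ be an interval with endpoints $a\le b$, and let $\phi$ be smooth. The Euler--Maclaurin formula states that
\begin{align*}
\frac qX\sum_{\substack{x\in XI\\x\equiv r\ (q)}}\phi\Bigl(\frac xX\Bigr)=\int_I\phi&+\sum_{j=1}^J\Bigl(\frac qX\Bigr)^j\bigl(\kappa_j\phi^{(j-1)}(b)+\kappa_j'\phi^{(j-1)}(a)\bigr)\\
&+O\Bigl(\Bigl(\frac qX\Bigr)^{J+1}\max_{l\le J+1}\sup_I|\phi^{(l)}|\Bigr).
\end{align*}
Here $\kappa_j$ and $\kappa_j'$ are constant multiples of the $j$th periodic Bernoulli function at $(bX-r)/q$ and $(aX-r)/q$, with suitable one-sided values when $j=1$.

Sort the sum $F_i(\balp_\lambda)$ into residue classes modulo $q$, and apply this formula in both variables to $e(c_i\bgam\cdot\nu(\bv))$. The derivatives of order $l$ of this function are $O((1+|\bgam|)^l)$. Let $E_{i,j}X^{-j}$ collect the terms that carry the factor $(q/X)^j$. Since $h\le X$, those with $j>J$ may be absorbed into the error. The last assertions follow from the corresponding properties of the Bernoulli functions.
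\end{proof}

\begin{lemma}\label{Vb}
One has $V_i(\lambda)\ll h^{\eps-1/3}$, and $\int_{h\le Q}|V_i|^{12}\,d\lambda\ll Q^\eps$ for $Q\ge2$.
\end{lemma}

\begin{proof}
The function $V_i$ does not depend on $X$, so we may take $X=Q^2$. Then $V_i=f_i+O(1/Q)$ for $h\le Q$, by Lemma \ref{EM}. The first bound follows from Lemma \ref{weyl} with $Q=2h$. The second follows from \eqref{twelve}, because $\{h\le Q\}$ has measure $O(Q^5)$.
\end{proof}

A dyadic dissection now shows that $\int_\Omega\prod_iV_i\,d\lambda$ converges absolutely, and uniformly in $\cB$. It equals $\fS\fJ(\cB)$, where
\[
\fS=\sum_{q=1}^\infty\sum_{\substack{\ba\bmod q\\(q,\ba)=1}}\prod_{i=1}^sS(q,c_i\ba),\qquad\fJ(\cB)=\int_{\R^4}\prod_{i=1}^su_i(c_i\bgam)\,d\bgam.
\]
These also converge absolutely, and $\fJ(\cB)$ is continuous in the endpoints of $\cB$.

\begin{proposition}\label{expand}
Let $J$ be the largest integer less than $(s-12)/4$. Then
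\[
N(X;\cB)=X^{2s-12}\Bigl(\fS\fJ(\cB)+\sum_{j=1}^J\Phi_j(X)X^{-j}+O\bigl(X^{\eps-(s-12)/4}\bigr)\Bigr),
\]
where $\Phi_j(X)\ll1$ is given by \eqref{Phi} below.
\end{proposition}

\begin{proof}
Put $Q=X^{3/4}$. By Lemma \ref{weyl}, \eqref{twelve} and H\"older's inequality, the set $\{\cH>Q\}$ contributes
\[
\ll X^{7(s-12)/4+12+\eps}=X^{2s-12-(s-12)/4+\eps}.
\]
The complementary set contributes $X^{2s-12}\int_{h\le Q}\prod_if_i\,d\lambda$. On it, the function $m=\max_i\max(|f_i|,|V_i|)$ satisfies
\begin{equation}\label{mb}
m\ll\min(1,X^\eps h^{-1/3})\quad\text{and}\quad\int_{h\le Q}m^{12}\,d\lambda\ll X^\eps.
\end{equation}

Let $P_j(\lambda;X)$ be the coefficient of $z^j$ in $\prod_i\bigl(V_i+\sum_{l=1}^JE_{i,l}z^l\bigr)$. We claim that
\begin{equation}\label{prod}
\prod_{i=1}^sf_i=\sum_{j=0}^JP_jX^{-j}+O\bigl((h/X)^{J+1}m^{s-J-1}\bigr).
\end{equation}
To see this, expand the factors one at a time. If the terms chosen so far have total order $j$ in $X^{-1}$, expand the next factor to order $J-j$ by Lemma \ref{EM}. Once a remainder is chosen, leave the later factors unexpanded. Each resulting error term has at most $J+1$ factors that are not of the form $f_i$ or $V_i$, and their product is $O((h/X)^{J+1})$. This proves \eqref{prod}.

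We have $s-J-13\ge0$ and $4J+16-s\ge0$. By \eqref{mb}, the error in \eqref{prod} therefore integrates to
\[
\ll X^{\eps-J-1}Q^{(4J+16-s)/3}=X^{\eps-(s-12)/4}.
\]
Next, $P_j\ll h^j\max_i|V_i|^{s-j}$ throughout $\Omega$. For $j\le J$ we have $4j<s-12$, so Lemma \ref{Vb} gives
\[
\int_{h>T}|P_j|\,d\lambda\ll T^{(4j+12-s)/3+\eps}\qquad(T\ge1).
\]
Hence the integral
\begin{equation}\label{Phi}
\Phi_j(X)=\int_\Omega P_j(\lambda;X)\,d\lambda
\end{equation}
converges uniformly in $X$ and is bounded. Extending the integral of $P_jX^{-j}$ from $\{h\le Q\}$ to $\Omega$ costs $O(X^{\eps-(s-12)/4})$. Finally, $\Phi_0=\fS\fJ(\cB)$.
\end{proof}

We next express the singular series and integral in terms of the volumes in \eqref{peyre}. For a real matrix $M$, write $G=M^TM$ and $dG=dG_{11}\,dG_{12}\,dG_{22}$.

\begin{lemma}\label{local}
One has $\omega_\infty>0$ and
\[
\fS=\frac{\zeta(s-6)\zeta(s-7)}{\zeta(2)}\prod_p\Bigl(1-\frac1p\Bigr)\omega_p>0.
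\]
Moreover, there is a measure $\mu$ on the real $s\times2$ matrices, homogeneous of degree $2s-12$, with $\mu(\cB)=\fJ(\cB)$. Its image under $M\mapsto G$ is the measure $\pi\omega_\infty(\det G)^{(s-9)/2}dG$ on positive definite matrices.
\end{lemma}

\begin{proof}
For $g\in GL_2$ we have $\Psi(Mg)=\Psi(M)\operatorname{Sym}^3g$, and $\det\operatorname{Sym}^3g=(\det g)^6$. The map $\Psi$ is a submersion at each matrix of rank two, as one sees by moving two rows to $\be_1$ and $\be_2$. Thus the solutions of rank two carry the Leray measure $\mu_p=dM/d\Psi$ over each $\Q_p$, including $\Q_\infty=\R$. We first check that matrices of smaller rank contribute nothing to the local densities.

The image under $\Psi$ of Lebesgue measure on $\cB$ has an integrable Fourier transform. It therefore has a continuous density, with value $\fJ(\cB)$ at the origin. By scaling, the same holds for any bounded box. Consequently the measures $\eta^{-4}\kappa(\Psi(M)/\eta)\,dM$ converge weakly as $\eta\to0$ to a measure $\mu$ with $\mu(\cB)=\fJ(\cB)$. The limit is the same for every continuous compactly supported $\kappa\ge0$ of integral $1$. A change of variables now gives $\mu(Eg)=|\det g|^{s-6}\mu(E)$.

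The matrices of rank at most one in the unit ball are covered by $O(1/\eta)$ rotations $Eg$ of the set $E=\{|\bx|\le1,\ |\by|\le\eta\}$. Since $\mu(E)\ll\eta^{s-6}$, they form a null set. Hence $\mu=\mu_\infty$.

Similarly, $\fS$ is an absolutely convergent product $\prod_p\sigma_p$. The image under $\Psi$ of Haar measure on $\Z_p^{2s}$ has a continuous density, with value $\sigma_p$ at the origin. The corresponding value for $\Z_p^{2s}g$ is $|\det g|_p^{s-6}\sigma_p$. There are $O(p^j)$ sets $\Z_p^{2s}g$ with $g$ integral and $|\det g|_p=p^{-j}$, and they cover a neighbourhood of the matrices in $\Z_p^{2s}$ of rank at most one. Letting $j\to\infty$, we see that $\sigma_p=\mu_p(\Z_p^{2s})$.

On a standard chart of the Grassmannian, write $M=M_Zg$, where $M_Z$ consists of the $2\times2$ identity matrix and a block $Z$. Then $dM=|\det g|_p^{s-2}dg\,dZ$, so
\[
d\mu_p=|\det g|_p^{s-8}\,dg\,\frac{dZ}{d\Psi(M_Z)}.
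\]
Let $H_p(M)$ be the norm of the Pl\"ucker vector of $M$, using the maximum norm when $p$ is finite. By adjunction, Peyre's measure on $\mathcal F(\Q_p)$ is $d\omega_p=H_p(M_Z)^{6-s}dZ/d\Psi(M_Z)$. Choose a basis $M_0$ of each line, orthonormal if $p=\infty$, and a $\Z_p$-basis of the integral vectors on the line otherwise. Then $H_p(M_0)=1$, and in the coordinates $M=M_0g$ we obtain
\[
d\mu_p=|\det g|_p^{s-8}\,dg\,d\omega_p.
\]

For finite $p$, integration over integral $g$ gives
\[
\sigma_p=\frac{(1-p^{-1})(1-p^{-2})}{(1-p^{6-s})(1-p^{7-s})}\,\omega_p,
\]
which proves the formula for $\fS$. For $p=\infty$ we have $G=g^Tg$, and the image of $dg$ is $\pi(\det G)^{-1/2}dG$. This proves the last assertion.

Finally, $\Q_p^\times$ has at most nine classes modulo cubes. We can therefore find two disjoint pairs $\{i,j\}$ for which $c_i/c_j$ is a cube in $\Q_p$. Each pair supports a point of \eqref{hyp}, and the line joining the two points lies on \eqref{hyp}. Thus $\omega_p>0$ for all $p\le\infty$.
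\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Proposition \ref{expand} with $\cB=[-1,1]^{2s}$. The constant $\sigma=\fS\fJ(\cB)$ is positive by Lemma \ref{local}. By Lemma \ref{EM}, each truncation of \eqref{Phi} to a set $\{h\le T\}$ has an integer period in $X$.

Now suppose that $s\ge17$. As $P_1$ is linear in the $E_{i,1}$, the mean value of $\Phi_1(X)$ over real $X$ is zero. For natural numbers $n$ and $0\le\theta<1$ we have $N_s(n+\theta)=N_s(n)$, whence
\[
\Phi_1(n+\theta)=\Phi_1(n)-(2s-12)\sigma\theta+o(1)\qquad(n\to\infty),
\]
uniformly in $\theta$. Averaging over $\theta$ and $n$ shows that $\Phi_1(n)$ has mean value $(s-6)\sigma$.
\end{proof}

\section{Lines of bounded height}\label{s5}

Call a lattice of rank two in $\Z^s$ \emph{admissible} if it spans a line in $\cU$. Let $L(B)$ count the admissible lattices of determinant at most $B$. A lattice of rank two has $\sum_{d\mid n}d$ sublattices of index $n$, so
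\begin{equation}\label{LR}
L(B)=\sum_{n\ge1}\Bigl(\sum_{d\mid n}d\Bigr)R(B/n).
\end{equation}
Every lattice has a \emph{reduced} basis, satisfying $2|\bx\cdot\by|\le|\bx|^2\le|\by|^2$. For such a basis, $|\bx||\by|$ is at most twice the determinant. If both inequalities are strict, the only reduced bases are $(\pm\bx,\pm\by)$. We begin by showing that lattices with a very unbalanced reduced basis are rare.

\begin{lemma}\label{cusp}
Let $1\le X\le Y$. The number of admissible lattices having a basis with $|\bx|\le X$ and $|\by|\le Y$ is $O\bigl((XY)^{s-6+\eps}(X/Y)^{1/4}\bigr)$.
\end{lemma}

\begin{proof}
Each such lattice has at least $Y/X$ bases $(\bx,\by+n\bx)$ with $|\by+n\bx|\le2Y$. Fix the support of $\bx$, which has size $a\ge5$. Let $T_a$ count the solutions of \eqref{sys} with this support, $|\bx|\le X$ and $|\by|\le2Y$. It suffices to prove that
\begin{equation}\label{Ta}
T_a\ll X^{s-27/4}Y^{s-21/4+\eps}.
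\end{equation}
Note that $s-27/4>6$.

By orthogonality, $T_a$ is at most the integral of a product of $a$ sums of the kind in Lemma \ref{mean} and $s-a$ sums $g(c_i\alpha_4;2Y)$. We apply H\"older's inequality to twelve of the factors and estimate the others trivially. When $a\ge12$ this gives $T_a\ll(XY)^{s-6+\eps}$. When $9\le a\le11$ it gives, by \eqref{hua},
\[
T_a\ll(XY)^{a/2+\eps}Y^{3(12-a)/4}Y^{s-12}\ll X^{a/2}Y^{s-3-a/4+\eps}.
\]
Both bounds imply \eqref{Ta}.

Suppose next that $5\le a\le8$. By \eqref{hua}, there are $O(X^{5+\eps})$ choices for $\bx$. The equations $\sum c_ix_i^2y_i=\sum c_ix_iy_i^2=0$ involve only the $a$ variables $y_i$ with $x_i\ne0$. By H\"older's inequality and periodicity, their number of solutions is at most
\[
\int_{[0,1)^2}\Bigl|\sum_{|y|\le2Y}e(\theta_1y+\theta_2y^2)\Bigr|^ad\bth\ll Y^\eps(Y^{a/2}+Y^{a-3}),
\]
by the classical quadratic case of Vinogradov's mean value theorem. This bound is independent of $\bx$. The other $s-a$ variables satisfy a cubic equation with at most $\int_0^1|g(\theta;2Y)|^{s-a}d\theta$ solutions.

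If $a\ge6$, then $s-a\ge5$, and \eqref{hua} gives $T_a\ll X^5Y^{s-21/4+\eps}$. If $a=5$, then $s-a\ge8$, and it gives $T_a\ll X^5Y^{s-11/2+\eps}$. Thus \eqref{Ta} holds in every case.
\end{proof}

\begin{lemma}\label{degen}
At most $O(P^{s+\eps})$ integer solutions of \eqref{sys} in $[-P,P]^{2s}$ fail to generate an admissible lattice.
\end{lemma}

\begin{proof}
For such a solution, some $s-4$ rows of $M$ are multiples of one primitive vector $\bd$ with $|\bd|\ll P$. There are $\ll\sum_\bd(P/|\bd|)^{s-4}\ll P^{s-4}$ choices for these rows. By H\"older's inequality and \eqref{twelve}, there are then $O(P^{4+\eps})$ choices for the other four.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $\eta=1/(50s^2)$ and $P=B^{1/2+\eta}$. Consider first the lattices counted by $L(B)$ whose reduced bases have $|\by|>P$. Applying Lemma \ref{cusp} with dyadic values $Y\ge P$ and $X=4B/Y$, we find that there are $O(B^{s-6-\eta/2+\eps})$ of them.

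The reduced bases of the other lattices lie in the set $\mathcal R$ of matrices with
\begin{equation}\label{reg}
2|G_{12}|\le G_{11}\le G_{22}\le P^2,\qquad\det G\le B^2.
\end{equation}
Partition $[-1,1]^{2s}$ into $n^{2s}$ equal cubes $\cB$, where $n=\lfloor P^{1/(10s+5)}\rfloor$. For each of them, Proposition \ref{expand} and Lemma \ref{local} give
\[
N(P;\cB)=\fS\mu(P\cB)+O(P^{2s-12-1/5}).
\]
If $P\cB$ contains a matrix giving equality somewhere in \eqref{reg}, then one of
\[
2G_{12}\pm G_{11},\quad G_{22}-G_{11},\quad G_{22}-1,\quad\det G-B^2P^{-4}
\]
is $O(1/n)$ throughout $\cB$. These conditions confine the bounded matrix $G$ to a set of Lebesgue measure $O(1/n)$. By Lemma \ref{local}, such cubes have total $\mu$-measure $O(1/n)$. Every other cube $P\cB$ lies wholly inside or wholly outside $\mathcal R$.

Since $n^{2s}P^{-1/5}\le1/n$, the number of integer solutions in $\mathcal R$ is
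\[
\fS\mu(\mathcal R)+O(P^{2s-12}/n),
\]
and the same holds if the inequalities in \eqref{reg} are made strict. Our choice of $\eta$ ensures that $P^{2s-12}/n\ll B^{s-6-\eta}$. Lemma \ref{degen} removes the inadmissible solutions within the same error. Hence
\[
L(B)=\tfrac14\fS\mu(\mathcal R)+O(B^{s-6-\eta/3}).
\]

To evaluate $\mu(\mathcal R)$, write
\[
G=\frac tv\begin{pmatrix}1&u\\u&u^2+v^2\end{pmatrix},\qquad dG=2t^2\,dt\,\frac{du\,dv}{v^2}.
\]
The conditions \eqref{reg} say that $t\le B$, that $u+iv$ lies in the usual fundamental domain for the modular group, and that $G_{22}\le P^2$. The domain has hyperbolic area $\pi/3$. The last condition can fail only where $v\gg B^{2\eta}$, a region of area $O(B^{-2\eta})$. Lemma \ref{local} thus gives
\[
\mu(\mathcal R)=\frac{2\pi^2\omega_\infty}{3(s-6)}B^{s-6}+O(B^{s-6-2\eta}).
\]
On inserting the formula for $\fS$, we obtain
\[
L(B)=\zeta(s-6)\zeta(s-7)\,CB^{s-6}+O(B^{s-6-\eta/3}).
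\]
This holds trivially for $0<B<1$ as well. The coefficients in \eqref{LR} have Dirichlet series $\zeta(z)\zeta(z-1)$, whose reciprocal converges absolutely for $z>2$. Inverting \eqref{LR} therefore proves the formula with $\delta=\eta/3$. The positivity of $C$ is contained in Lemma \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We use two classical consequences of the circle method \cite{Da,Va}. For a fixed diagonal cubic form with $n\ge9$ non-zero coefficients, each value is taken $O(T^{n-3})$ times in a box of side $T\ge1$, uniformly in the value. Also, the number of its zeros in the dilate by $T$ of a fixed ellipsoid centred at the origin is asymptotic to a positive multiple of $T^{n-3}$.

Every rational line outside $\cU$ contains a primitive integer point $\bz$ whose support $I$ has size $a\in\{2,3,4\}$. Let $n_\bz(B)$ count the rational lines through $\bz$ of height at most $B$. Up to sign, these lines correspond to primitive classes $\overline\by\in\Z^s/\Z\bz$. The height is $|\bz||\overline\by|$, where $|\overline\by|$ is the length of the component of $\by$ orthogonal to $\bz$. Write $\by=(\by',\by'')$ according to $I$ and its complement.

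The quadratic form $\sum_{i\in I}c_iz_iy_i^2$ is non-degenerate, and $\bz$ is isotropic for it. The two middle equations of \eqref{sys} say that $\by'$ is isotropic and orthogonal to $\bz$ for this form. The induced form on $\bz^\perp/\Q\bz$ is non-degenerate of dimension $a-2$. It is isotropic precisely when $a=4$ and $\prod_{i\in I}c_iz_i$ is a square, in which case we call $\bz$ \emph{split}. If $\bz$ is not split, then $\overline{\by'}=0$, and we set $t=0$ below. If $\bz$ is split, then $\overline{\by'}=t\overline\bw$, with $t\in\Z$ and $\overline\bw$ one of two fixed primitive classes. The remaining equation of \eqref{sys} becomes
\begin{equation}\label{last}
t^3\sum_{i\in I}c_iw_i^3+\sum_{i\notin I}c_iy_i^3=0.
\end{equation}

We apply the classical asymptotic formula to \eqref{last}, summing over $t$ separately if its coefficient vanishes. M\"obius inversion then gives constants $\kappa_\bz>0$ with
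\[
n_\bz(B)\sim\begin{cases}\kappa_\bz B^{s-5}&\text{if }a=2,\\ \kappa_\bz B^{s-6}&\text{if $a=3$ or $\bz$ is split.}\end{cases}
\]
In the remaining case $n_\bz(B)\ll B^{s-7}$.

To sum over $\bz$ we need a uniform bound when $a\ge3$. The lines with $\by''=\mathbf0$ lie on finitely many smooth cubic surfaces, so there are $O(1)$ of them in all. For the others we have $1\le|\by''|\le B/|\bz|$. We also have $|t|\le B$, because $|\bz||\overline\bw|\ge1$. By \eqref{last}, the number of these lines through $\bz$ is $O(B^{s-6}|\bz|^{7-s})$.

The sum of $|\bz|^{7-s}$ over non-zero integer vectors with at most four non-zero coordinates converges. Moreover, two distinct points lie on at most one line. By dominated convergence, the number of lines of height at most $B$ through some point with $a\in\{3,4\}$ is therefore $(C_2+o(1))B^{s-6}$. Here $C_2$ is the sum of $\kappa_\bz$ over the points $\pm\bz$ that have $a=3$ or are split.

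There are only finitely many points with $a=2$, and there is one precisely when some $c_i/c_j$ with $i\ne j$ is a cube. Combining these counts with Theorem \ref{T2} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A. B. Altman and S. L. Kleiman, \emph{Foundations of the theory of Fano schemes}, Compositio Math. 34 (1977).

\bibitem{Ba} R. C. Baker, \emph{Diophantine inequalities}, Oxford University Press, 1986.

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sobolev improving for averages over curves in $\R^4$}, Adv. Math. 393 (2021).

\bibitem{Bir} B. J. Birch, \emph{Homogeneous forms of odd degree in a large number of variables}, Mathematika 4 (1957).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).

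\bibitem{Br14} J. Brandes, \emph{Forms representing forms and linear spaces on hypersurfaces}, Proc. London Math. Soc. 108 (2014).

\bibitem{Br21} J. Brandes, \emph{The density of rational lines on hypersurfaces: a bihomogeneous perspective}, arXiv:2008.08962.

\bibitem{Bra} R. Brauer, \emph{A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. 51 (1945).

\bibitem{BCR} T. Browning, S. Chan and N. Rome, \emph{Rational lines on pairs of quadrics and cubic hypersurfaces}, arXiv:2611.17764.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces, II}, arXiv:math/0505186.

\bibitem{Da} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem{DM} O. Debarre and L. Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. 312 (1998).

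\bibitem{FMT} J. Franke, Yu. I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, arXiv:1912.09798.

\bibitem{Pa00} S. T. Parsell, \emph{The density of rational lines on cubic hypersurfaces}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{Pa12} S. T. Parsell, \emph{Hua-type iteration for multidimensional Weyl sums}, Mathematika 58 (2012).

\bibitem{PY} S. T. Parsell and K. Yeon, \emph{On the density of rational lines on diagonal cubic hypersurfaces, II}, arXiv:2605.30549.

\bibitem{Pe} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

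\bibitem{Sc} D. Schindler, \emph{Counting rational points on hypersurfaces and higher order expansions}, J. Number Theory 173 (2017).

\bibitem{Schm} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968).

\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{VW} R. C. Vaughan and T. D. Wooley, \emph{The asymptotic formula in Waring's problem: higher order expansions}, J. Reine Angew. Math. 742 (2018).

\bibitem{Ye} K. Yeon, \emph{On the density of rational lines on diagonal cubic hypersurfaces}, arXiv:2602.04654.

\bibitem{Zh} L. Zhao, MR3552298 (2016).

\end{thebibliography}

\end{document}
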